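\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ep}{\epsilon}

\begin{document}
\title[Strichartz estimates on the disk]{Sharp Strichartz estimates and the cubic Schr\"odinger equation on the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^4$ Strichartz estimate for the Dirichlet Schr\"odinger flow on the unit disk holds with a loss of $\frac16+\ep$ derivatives, and the bilinear estimate with a loss of $\frac13+\ep$. Hence the cubic Schr\"odinger equation on the disk is uniformly well posed in $H^s$ for $\frac13<s\le1$. The thresholds $\frac16$ and $\frac13$ are optimal.
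\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be the Dirichlet Laplacian on the unit disk $\D\subset\R^2$, and let $H^s$ be the domain of $(-\Delta)^{s/2}$. If $\lambda_{n,k}$ is the $k$th positive zero of the Bessel function $J_{|n|}$, the Schr\"odinger flow is given in polar coordinates by
$$e^{it\Delta}f=\sum_{n\in\mathbb Z,\ k\ge1}c_{n,k}\,\frac{J_n(\lambda_{n,k}r)}{\sqrt\pi\,|J_n'(\lambda_{n,k})|}\,e^{i(n\theta-t\lambda_{n,k}^2)},\qquad \|c\|_{\ell^2}=\|f\|_{L^2}.$$
We ask for which $s$ one has
\begin{equation}\label{str}
\|e^{it\Delta}f\|_{L^4([0,1]\times\D)}\le C\|f\|_{H^s},
\end{equation}
and for which $s$ the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\pm|u|^2u
\end{equation}
is \emph{uniformly well posed} in $H^s$, meaning that each bounded set of data has a local flow which is uniformly continuous.

On the square torus both hold for all $s>0$ by Bourgain \cite{Bo}, and decoupling extends this to all flat tori \cite{BD}. On the sphere the threshold for \eqref{nls} is $1/4$, by Burq--G\'erard--Tzvetkov \cite{BGT05}. The same authors showed in 2003 that on the disk, whispering gallery modes rule out uniform well-posedness of the focusing equation for $s<1/3$ \cite{BGT03}. These modes also force $s\ge1/6$ in \eqref{str}. It has remained open whether they are the worst obstruction.

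After work of Anton \cite{An1}, the best positive results known to us are \eqref{str} with $s=1/3$, by Blair--Smith--Sogge \cite{BSS}, and well-posedness for $s>2/3$, by Jiang \cite{Ji}. These hold on general domains. Like the analysis of a model convex domain by Ivanovici \cite{Iv}, they treat frequency $N$ on time intervals of length at most $1/N$, and adding up such intervals costs at least $1/4$ of a derivative in \eqref{str}. More is known for radial data \cite{Tz,BB}, which contain no whispering gallery modes. Our model result is the following.

\begin{theorem}\label{model}
The estimate \eqref{str} holds for every $s>1/6$, and fails for $s<1/6$.
\end{theorem}

The nonlinear problem calls for a version with two different frequencies.

\begin{definition}
A \emph{solution of frequency $N$} is a function $e^{it\Delta}f$ such that $\|f\|_{L^2}\le1$ and $c_{n,k}=0$ unless $N\le\lambda_{n,k}<2N$.
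\end{definition}

\begin{theorem}\label{main}
If $u$ and $v$ are solutions of frequencies $N$ and $M$, then for every $\ep>0$,
$$\|uv\|_{L^2([0,1]\times\D)}+N^{-1}\|v\nabla u\|_{L^2([0,1]\times\D)}\le C_\ep\min\{M,N\}^{1/3+\ep}.$$
\end{theorem}

With \cite{BGT03}, this locates the threshold for \eqref{nls}.

\begin{corollary}\label{wp}
For either sign, \eqref{nls} is uniformly well posed in $H^s$ when $1/3<s\le1$.
\end{corollary}

We do not decide the endpoints $s=1/6$ and $s=1/3$.

Our scheme is the one that Biswas--Gilula--Li--Schwend--Xi \cite{BGLSX} use to decouple the curve $(t,t^{1+\nu})$. They cut dyadically around the degenerate point, rescale each piece to unit curvature, and run the iteration of Pramanik--Seeger \cite{PS} with constants independent of the piece. The spectrum of the disk is described by lattice points and the dilates of a plane curve \cite{CdV}, and at the glancing direction that curve has the shape $(t,t^{3/2})$. We cut around this point and around the caustic of each mode.

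Two different curvatures then appear. The radial variable sees an elliptic surface, which decouples the solution into blocks without loss. On a block the eigenvalues are a hyperbolic function of the lattice point $(n,k)$. This causes a loss, but one no larger than that of the whispering gallery modes. For distant frequencies we also use local conservation of mass, in the spirit of \cite{PV}.

Section 2 proves Theorem \ref{model} in a localized form. Section 3 uses that form to prove Theorem \ref{main} and Corollary \ref{wp}.

\medskip
{\bf Notation.}

$A\lesssim B$ means $A\le CB$, where $C$ may depend on $\ep$ and on Lebesgue exponents, and $A\sim B$ means $A\lesssim B\lesssim A$. Frequencies may be assumed large, since the estimates are trivial otherwise.

$\|\cdot\|_p$ is taken over $t\in\R$ with the weight $(1+t^2)^{-1}$, and over $\D$, $\T$ or $\T^2$ in the other variables. Coefficient sequences satisfy $\|c\|_{\ell^2}\le1$, and $\lambda$ stands for $\lambda_{n,k}$.

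\section{Proof for the model case $M=N$}

By reflection in $\theta$ we may take $n\ge0$. Define functions $F>0$ and $\alpha\in(0,\pi/2]$ of $n\ge0$, $\kappa>0$ by
$$n=F\cos\alpha,\qquad \pi\kappa=F(\sin\alpha-\alpha\cos\alpha),$$
and put $E=F^2$. Let $\kappa_k=\frac2{3\pi}|a_k|^{3/2}$, where $a_k$ is the $k$th zero of the Airy function. The uniform asymptotics of Bessel zeros \cite{Ol54,Ol} give
\begin{equation}\label{zeros}
\lambda_{n,k}^2=E(n,\kappa_k)+O(1),\qquad \kappa_k=k-\tfrac14+O(1/k).
\end{equation}
We identify the mode $(n,k)$ with the point $(n,\kappa_k)$.

Fix a small $c_0>0$. The \emph{class} $(N,\beta)$ consists of the modes with $N\le\lambda<2N$ and $\beta\le\alpha<(1+c_0)\beta$. In this class $k\sim N\beta^3$, so $\beta\gtrsim N^{-1/3}$, and $O(\log N)$ classes cover frequency $N$. We write
$$H=(N/\beta)^{1/2},\qquad\text{so that}\qquad \beta^{-2}\lesssim H\lesssim N^{2/3},\quad N\beta^3=(\beta^2H)^2.$$
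A \emph{wave} of class $(N,\beta)$ with shift $j\in\{0,\pm1,\pm2\}$ is a sum over the class of the form
$$u=\sum c_{n,k}\,y_{n,k}(r)\,e^{i((n+j)\theta-t\lambda^2)},\qquad y_{n,k}(r)=\frac{J_{n+j}(\lambda r)}{\sqrt\pi\,|J_n'(\lambda)|}.$$
Waves with shift $0$ are solutions. By the Bessel recurrences, applying $N^{-1}\nabla$ to a wave produces waves whose shift differs by one.

The next statement contains Theorem \ref{model}.

\begin{proposition}\label{L4}
Let $u$ be a wave of class $(N,\beta)$ whose values of $\lambda$ lie in an interval of length $h$. Then
$$\|u\|_4^4\lesssim N^\ep\big(\beta^{-2}+\min\{h,H\}\big).$$
\end{proposition}

We need two further facts about Bessel functions. Put $m=|n+j|$, and call $r_*=m/\lambda$ the caustic radius of the mode. Then
\begin{equation}\label{size}
|y_{n,k}(r)|\lesssim\beta^{-1/2}|r^2-r_*^2|^{-1/4}\times
\begin{cases}1,&r>r_*,\\ \exp\big(-\frac13Nr_*^{-2}(r_*^2-r^2)^{3/2}\big),&r<r_*.\end{cases}
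\end{equation}
This follows from the inequalities in \cite[\S8.5 and \S13.74]{Wa}. With the Wronskian relation, the latter also give $J_n'(\lambda)^2\gtrsim\beta/N$.

Next let $z>m$ and $\zeta=(z^2-m^2)^{1/2}\ge z^{2/3}$. Debye's expansion, with the error bounds of \cite[Ch.~10]{Ol}, states that for every $l_0$,
\begin{equation}\label{debye}
J_m(z)=\zeta^{-1/2}\Big(\operatorname{Re}\Big[e^{iS}\sum_{l<l_0}\zeta^{-l}Q_l(m^2/\zeta^2)\Big]+O\big((z^2/\zeta^3)^{l_0}\big)\Big).
\end{equation}
Here $S=\zeta-m\arccos(m/z)$ and $Q_l$ is a polynomial of degree $l$.

The decoupling theorem is used in the following form.

\begin{theorem}[Bourgain--Demeter \cite{BD}]\label{dec}
Let $d\in\{1,2\}$ and $2\le p\le2(d+2)/d$. Let $g$ be bounded in $C^3([0,1]^d)$, with uniformly definite Hessian. Tile $[0,1]^d$ by cubes $Q$ of side $\delta^{1/2}$, and let $f_Q$ have Fourier support within $O(\delta)$ of the graph of $g$ over $Q$. Then
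$$\Big\|\sum_Qf_Q\Big\|_{L^p(\R^{d+1})}\lesssim\delta^{-\ep}\Big(\sum_Q\|f_Q\|_{L^p(\R^{d+1})}^2\Big)^{1/2}.$$
\end{theorem}

As usual, one may add dummy variables and make affine changes of variable. One may also insert on both sides a weight $\varpi$ which is \emph{tempered at scale} $R\ge1/\delta$, that is, $\varpi(z+z')\lesssim\varpi(z)(1+|z'|/R)^4$. Means over periodic variables are limits of such weighted integrals. Thus the theorem applies to our norms whenever the neighborhood has thickness $\gtrsim1$ in the frequency dual to $t$.

\medskip
We now describe $E$ on the part $\Sigma$ of the cone $\beta\le\alpha\le(1+c_0)\beta$ where $F\sim N$. Lengths are measured in the metric $dn^2+\beta^{-4}d\kappa^2$. Along a straight line put $P=F\alpha'$. Then
$$n'=F'\cos\alpha-P\sin\alpha,\qquad \pi\kappa'=F'(\sin\alpha-\alpha\cos\alpha)+P\alpha\sin\alpha .$$
This system has determinant $\sin^2\alpha$, so the speed is comparable to $|F'|+|P|$. It also gives
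\begin{equation}\label{dF}
\sin\alpha\,dF=\alpha\,dn+\pi\,d\kappa,\qquad \partial_\kappa E\sim H^2.
\end{equation}
Differentiating, we get $F''=-P^2/F$ and $P'=-P(F'+2P\cot\alpha)/F$. Hence
\begin{equation}\label{hess}
E''=2(F'^2-P^2),\qquad E'''=8P^3\cot\alpha/F.
\end{equation}
In particular the Hessian of $E$ is bounded on $\Sigma$. Since $FP\sin^2\alpha=\pi(n\kappa'-\kappa n')$ is constant, on a segment $I\subset\Sigma$ with unit speed we have $|P||I|\lesssim N\beta$, and so $|E'''|\lesssim1/|I|$. Finally,
\begin{equation}\label{axes}
\partial_n^2E=2\,\frac{\alpha^2-(1-\alpha\cot\alpha)^2}{\sin^2\alpha}\sim1,\qquad
\partial_\kappa^2E=2\pi^2\,\frac{1-\cot^2\alpha}{\sin^2\alpha}.
\end{equation}

In the next two lemmas $f(t,\theta)=\sum c_{n,k}e^{i(n\theta-t\lambda^2)}$ is a sum over modes of the class $(N,\beta)$. The first one adjoins a variable dual to $k$, a device familiar from the study of generalized Dirichlet sequences; see \cite{FGM}.

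\begin{lemma}\label{strip}
Let $I\subset\Sigma$ be a segment along which $|E''|\sim1$ at unit speed. Suppose that the modes of $f$ lie within distance $w\ge\beta^{-2}$ of $I$, and put $d=2+|I|+w$. Then
$$\|f\|_4^4\lesssim d^\ep\beta^2w\,\min\{1+d/H,\ \beta^2H\}.$$
\end{lemma}

\begin{proof}
Let $\tilde f=\sum c_{n,k}e^{i(n\theta+k\phi-t\lambda^2)}$. We claim that
\begin{equation}\label{L6}
\|\tilde f\|_6^6\lesssim d^\ep(\beta^2w)^2.
\end{equation}
Let $q(s)$ parametrize the line of $I$ by arclength. Attach to each mode the parameter $s$ of the orthogonal projection of $(n,k-\frac14)$, which is affine in $(n,k)$. Modes that project outside $I$ form two pieces of diameter $O(w)$, and we set these aside.

Replacing $\kappa_k$ by $k-\frac14$ moves a point by $O(\beta^{-2})$. By \eqref{dF}, it changes any linearization of $E$ by $O(H^2/k)=O(\beta^{-4})$. So when $s$ is confined to an interval of length $\ell\in[w,|I|]$, Taylor's formula and \eqref{zeros} give
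$$\lambda^2=E(q(s))+(\text{an affine function of }(n,k))+O(w\ell).$$
After rescaling, Theorem \ref{dec} for curves, with $p=6$ and $\delta=w/\ell$, splits this interval into intervals of length $(w\ell)^{1/2}$. After $O_\ep(1)$ repetitions, all pieces have diameter $O(wd^\ep)$.

Each piece involves $O(\beta^2wd^\ep)$ values of $k$. By Bernstein's inequality in $\phi$ and Minkowski's inequality, its $L^6$ norm is
$$\lesssim(\beta^2wd^\ep)^{1/3}\Big(\sum_k\|f_k\|_6^2\Big)^{1/2},$$
where $f_k$ collects its terms with a given $k$. By \eqref{axes} and Theorem \ref{dec}, $\|f_k\|_6$ is at most $Cd^\ep$ times the $\ell^2$ norm of its coefficients. Renaming $\ep$, we obtain \eqref{L6}.

Taylor's formula and \eqref{dF} also show that
$$k=b_0+b_1n+b_2\lambda^2+O(B),\qquad |b_2|\lesssim1,$$
with $B=1+d^2/H^2$. The same holds trivially with $B=(\beta^2H)^2$, and we take the smaller value. The function $g=e^{-ib_0\phi}\tilde f(t+b_2\phi,\theta-b_1\phi,\phi)$ has frequencies $O(B)$ in $\phi$, and
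$$|f|^6\le\int_0^1\big(|g|^6+6|g|^5|\partial_\phi g|\big)\,d\phi .$$
Applying \eqref{L6} to $g$ and to $B^{-1}\partial_\phi g$ yields $\|f\|_6^6\lesssim d^\ep B(\beta^2w)^2$. The points $(n,\lambda^2)$ are separated, so $\|f\|_2\lesssim1$. We conclude by $\|f\|_4^4\le\|f\|_2\|f\|_6^3$.
\end{proof}

\begin{lemma}\label{blocks}
\textup{(a)} Suppose that on the modes of $f$, $\lambda$ ranges over an interval of length $h$ and $\alpha$ over an interval of length $w/N$, where $w\lesssim H$ and $hw\lesssim H^2$. Then
$$\|f\|_4^4\lesssim(2+h+w+\beta^{-2})^\ep\big(1+\beta^2\min\{h,H\}\big).$$

\textup{(b)} Suppose that $n$ ranges over an interval of length $D\ge1$. Then
$$\|f\|_4^4\lesssim N^\ep\beta^4H(\beta^{-2}+D).$$
\end{lemma}

\begin{proof}
(a) If $h\ge w$, take for $I$ a segment of length $\sim h$ on a ray through the origin. There $P=0$, so $E''\sim1$. Up to the $\ep$ power, Lemma \ref{strip} gives the bound
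$$(1+\beta^2w)\min\{1+h/H,\beta^2H\}.$$
This is $O(1+\beta^2h)$ if $h\le H$. If $h>H$ it is $O(\beta^2H+\beta^2wh/H)=O(\beta^2H)$.

If $h<w$, take for $I$ the chord of a level curve of $F$ through one of the modes, over the given range of $\alpha$. On it $|F'|\lesssim|I|/N\lesssim c_0$, so $-E''\sim1$, and $F$ varies by $O(w^2/N)=O(1/\beta)$. The modes are therefore within $O(h+\beta^{-2})$ of $I$, and $d\lesssim H$. Lemma \ref{strip} gives the bound $1+\beta^2h$.

(b) We may assume $D\lesssim N$. If $\beta\le1/2$, then $|E''|\sim1$ on lines $n=\text{const}$ by \eqref{axes}. The claim is then Lemma \ref{strip} with $w\sim\beta^{-2}+D$.

If $\beta>1/2$, Bernstein's inequality in $\theta$ reduces the claim to $\|f\|_4^4\lesssim N^{1/2+\ep}$ for a single $n$. Now $\lambda^2=E(n,k-\frac14)+O(1)$, and this curve has an inflection point at $\alpha=\pi/4$. Cut it into the piece $|\alpha-\pi/4|\le N^{-2/3}$ and $O(\log N)$ arcs where $|\alpha-\pi/4|\sim\sigma\ge N^{-2/3}$.

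Such an arc contains $O(\sigma N)$ values of $k$, and on it $|\partial_\kappa^2E|\sim\sigma$ and $|\partial_\kappa^3E|\lesssim1/N$. After rescaling to unit curvature, Theorem \ref{dec} splits it into intervals of length $\sigma^{-1/2}$. By Bernstein's inequality, $\|\tilde f\|_6^6\lesssim N^\ep\sigma^{-1}$. On the central piece this holds without decoupling, with $\sigma=N^{-2/3}$. The last step of Lemma \ref{strip}, with $B=\sigma N$, gives $\|f\|_4^4\lesssim N^{1/2+\ep}$ on each piece.
\end{proof}

The last lemma is a case of variable coefficient decoupling \cite{BHS,ILX}. Its phase has a special form, so the proof is short.

\begin{lemma}\label{var}
Let $\Psi(X,\omega)$ have bounded derivatives of each order on $[0,1]\times[0,1]^2$. Assume that $\Psi(0,\cdot)=0$ and that $D_\omega^2\partial_X\Psi$ is uniformly definite. For $\mu\ge1$ and finitely supported $c$, put
$$T_Q(X,z)=\sum_{\omega\in Q}c_\omega e^{i(z\cdot\omega+\mu\Psi(X,\omega))}.$$
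If $\varpi(z)$ is tempered at scale $\mu$, then
$$\|T_{[0,1]^2}\|_{L^4(dX\,\varpi dz)}\lesssim\mu^\ep\Big(\sum_Q\|T_Q(0,\cdot)\|_{L^4(\varpi dz)}^2\Big)^{1/2},$$
where $Q$ runs over a tiling by dyadic squares of side $\sim\mu^{-1/2}$.
\end{lemma}

\begin{proof}
Let $Q$ have side $d$, where $\mu d^2=R^2\ge1$, and let $X$ range over $[X_1,X_1+1/R]$. For $\omega\in Q$,
$$\mu\Psi(X,\omega)=\mu\Psi(X_1,\omega)+\mu(X-X_1)\partial_X\Psi(X_1,\omega)+a(X)+b(X)\cdot\omega+e(X,\omega),$$
with $|b|\lesssim\mu$ and $|\partial_\omega^le|\lesssim d^{-|l|}$. The term $b$ translates $z$, and $e^{\pm ie}$ are bounded multipliers for frequencies in $Q$. So the last three terms change the norms in $z$ only by constant factors.

Without these terms, Theorem \ref{dec} applies with $\delta=R/\mu$. It splits $Q$ into squares $Q'$ of side $d'$ with $\mu d'^2\sim R$. On $Q'$ the remaining phase increment is affine in $\omega$, up to a symbol of size $R|X-X_1|$. The norms in $z$ thus vary polynomially in that quantity, and the Schwartz tails in $X$ are absorbed. Adding the intervals of length $1/R$ by Minkowski's inequality, we get
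$$\|T_Q\|_{L^4(dX\,\varpi dz)}\lesssim\mu^\ep\Big(\sum_{Q'\subset Q}\|T_{Q'}\|^2_{L^4(dX\,\varpi dz)}\Big)^{1/2}.$$

Each step replaces $\mu d^2$ by its square root. After $O_\ep(1)$ steps we have $\mu d^2\le\mu^\ep$, and the triangle inequality brings us to $d\sim\mu^{-1/2}$. For such squares the norm in $z$ at any $X$ is comparable to the norm at $X=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L4}]
We may assume $m=n+j$, since the at most two other values of $n$ can be treated one at a time.

For each mode, take a Whitney decomposition of $[0,1]\setminus\{r_*\}$ into dyadic intervals with $|J|\le\operatorname{dist}(J,r_*)\le4|J|$. Intervals with $|J|\le N^{-10}$ contribute $O(1)$ in total, because $|y_{n,k}|\lesssim N^{2/3}$ and there are $O(N^2)$ modes. Each mode then uses $O(\log N)$ intervals, and each $r$ lies in $O(\log N)$ intervals. It therefore suffices to prove the bound over $r\in J$, when all modes of $u$ use $J$.

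Put
$$\rho=\sup J,\qquad\nu=(|J|/\rho)^{1/2},\qquad\Xi=N\nu,\qquad\mu=N\rho\nu^3,\qquad\eta=m/\rho.$$
By \eqref{size}, $|y_{n,k}|\lesssim(\beta\rho\nu)^{-1/2}$ on $J$, and
\begin{equation}\label{weight}
(\beta\rho\nu)^{-2}\int_Jr\,dr\sim\beta^{-2}.
\end{equation}
Also $\lambda^2=\eta^2+O(\Xi^2)$. Decoupling for the parabola in $(t,\theta)$, at each fixed $r$, lets us assume that $|\eta-\eta_0|\le\Xi+1$ for some $\eta_0=O(N)$.

Suppose first that $\mu\le N^\ep$. Then $\lambda$ varies by $O(\Xi+1)$, and $r_*$ by $O(\rho\nu^2)$. Since $\cos\alpha=r_*+O(1/N)$, the quantity $N\alpha$ varies by $O(w)$, where $w=(N\rho\nu^2+1)/\beta$. We have
$$w\lesssim N^{1/3+\ep}/\beta\lesssim N^\ep H,\qquad(\Xi+1)w\lesssim N^\ep H^2.$$
Split the range of $\alpha$ into $N^\ep$ parts. At each fixed $r$, absorb $y_{n,k}(r)$ into the coefficients and apply Lemma \ref{blocks}(a). By \eqref{weight}, this gives the desired bound.

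Suppose now that $\mu>N^\ep$. Modes with $r_*$ to the right of $J$ are negligible by \eqref{size}. For the others, $r\sim\rho$ and $\zeta\sim\rho\Xi$ on $J$, and $\rho^2\nu^2\lesssim1-r_*\lesssim\beta^2$. We use \eqref{debye} with $z=\lambda r$. The remainder is negligible for large $l_0$, because $\zeta^3/z^2\sim\mu$. Introduce
$$X=\frac{r-\inf J}{|J|},\qquad\omega_1=\frac{\eta-\eta_0}\Xi,\qquad\omega_2=\frac{\lambda^2-2\eta_0\eta+\eta_0^2}{\Xi^2}.$$
Then $\omega$ is bounded and affine in $(n,\lambda^2)$. Since $\partial_rS=(\lambda^2-m^2/r^2)^{1/2}$, we have $S=S|_{X=0}+\mu\Psi(X,\omega)$, where
$$\partial_X\Psi=\Big(\omega_2-\omega_1^2+\Big(\frac{\eta_0}N+\nu\omega_1\Big)^2\,\frac{1-\rho^2/r^2}{\nu^2}\Big)^{1/2}.$$

The radicand has bounded derivatives, and it is $\sim1$ on $O(1)$ small squares which cover the modes. Its coefficient of $\omega_1^2$ is $-\rho^2/r^2$. Hence $D^2_\omega\partial_X\Psi$ is uniformly negative definite. The amplitude in \eqref{debye}, multiplied by $(\rho\Xi)^{1/2}$, is uniformly smooth in $\omega$, and we remove it by a Fourier series. The variable dual to $\omega_2$ is $-\Xi^2t$, and $\Xi^2\ge\mu$, so our weight is tempered at scale $\mu$.

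Lemma \ref{var}, applied to each of the phases $\pm S$, now reduces us to sums $f(t,\theta)$ over squares of side $\mu^{-1/2}$ in $\omega$. On such a square, $\eta$ and $\xi=(\lambda^2-\eta^2)^{1/2}\sim\Xi$ vary by $O(L)$, where
$$L=\Xi\mu^{-1/2}=(N/\rho\nu)^{1/2}.$$
So $\lambda$ varies by $O(\min\{h,L\})$, and $\eta/\lambda$ by $O(\nu L/N)$. Therefore $N\alpha$ varies by $O(w)$, with $w=(\rho\nu L+1)/\beta$. Here $Lw\lesssim H^2$, and $w\lesssim H$ because $\rho\nu\lesssim\beta$. Lemma \ref{blocks}(a) and \eqref{weight} complete the proof.
\end{proof}

The bound in Proposition \ref{L4} is $O(N^{2/3+\ep})$. Summing over classes and dyadic $N$ proves \eqref{str} for $s>1/6$. Conversely, by \eqref{size} the normalized eigenfunction with $k=1$ has half of its mass in an annulus of width $O(n^{-2/3})$. By H\"older's inequality its $L^4$ norm is $\gtrsim n^{1/6}$. This proves Theorem \ref{model}.

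\section{Proof of Theorem \ref{main}}

Throughout, $M\le N$. We cannot afford any loss in $N$, so we first restate Proposition \ref{L4} with losses in $M$ alone. Let $x=-\log r$, so that $\partial_x=-r\partial_r$.

\begin{lemma}\label{high}
Let $u$ be a wave of class $(N,\beta)$ with shift $0$, in which $n$ ranges over an interval of length $M$, and $\lambda$ over one of length $h\lesssim M^2/N$. Assume that $N\le M^{10}$ or $\beta\gtrsim1/M$. Then for $2\le p<4$,
$$\|u\|_p+(N\beta)^{-1}\|\partial_xu\|_p\lesssim M^\ep\big(\beta^{-2}+\min\{h,H\}\big)^{1/4}.$$
Moreover $u$ and $\partial_xu$ are $O(N^{-100})$ outside the layer $A=\{1-r\le M^\ep\beta^2\}$.
\end{lemma}

\begin{proof}
Outside $A$, the exponent in \eqref{size} has size $\gtrsim N\beta^3M^{3\ep/2}$. Under either assumption this exceeds a positive power of $N$, which proves the last claim.

If $N\le M^{10}$, the bound for $\|u\|_p$ follows from Proposition \ref{L4}. Otherwise $h\lesssim1$, and $N\alpha$ varies by $O(M/\beta)=O(M^2)$. Lemma \ref{blocks}(a) then gives
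$$\|u(\cdot,r,\cdot)\|_4^2\lesssim M^\ep\sum|c_{n,k}|^2y_{n,k}(r)^2$$
for each $r$. Since $p<4$, \eqref{size} implies $\|y_{n,k}\|_{L^p(r\,dr)}\lesssim\beta^{-1/2}$, and Minkowski's inequality yields the bound.

For the derivative we use Bessel's equation,
\begin{equation}\label{ode}
\partial_x^2y_{n,k}=(n^2-\lambda^2r^2)y_{n,k}.
\end{equation}
Write $n^2-\lambda^2r^2=(n^2-\lambda^2)+\lambda^2(1-r^2)$. On $A$, both terms are $O(M^\ep N^2\beta^2)$. So $(N\beta)^{-2}\partial_x^2u$ obeys the same bound as $u$, up to $M^\ep$. As $u$ vanishes at $x=0$, integration by parts gives
$$\|\partial_xu\|_p^2\lesssim\|u\|_p\big(\|\partial_x^2u\|_p+\|\partial_xu\|_p\big),$$
and the lemma follows.
\end{proof}

Theorem \ref{main} will follow from the next proposition.

\begin{proposition}\label{bil}
Let $u$ be a solution of frequency $N$. Let $v$ be a wave of class $(M,\gamma)$ with shift $|j|\le1$, or the reflection of one. Then
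$$\|uv\|_{L^2([0,1]\times\D)}^2\lesssim M^{2/3+\ep}.$$
\end{proposition}

\begin{proof}
Let $\psi\ge1_{[0,1]}$ be a Schwartz function with compactly supported Fourier transform, and put $W=\psi(t)|v|^2$. We must bound $\int|u|^2W$. All bounds below for $W$ survive multiplication by powers of $1+t^2$, so the weight in our norms is harmless.

\smallskip
\emph{Step 1: localization of $u$.} The frequencies of $W$ are $O(M)$ in $\theta$ and $O(M^2)$ in $t$. By almost orthogonality, we may assume that the points $(n,\lambda^2)$ of $u$ lie in one $M\times M^2$ box, and by symmetry that $n\ge0$.

Suppose that $N>M^{10}$ and that some mode in the box has $\alpha\le c/M$, with $c$ small. Then $\alpha\le2c/M$ on the whole box. By \eqref{dF}, all its modes have the same $k$, and hence the same $n$. So $|u|^2$ is a function of $r$ alone, and by \eqref{size} it is negligible unless $1-r\le1/M$. For such $r$, \eqref{size} gives $\iint W\,dt\,d\theta\lesssim\gamma^{-2}\lesssim M^{2/3}$, and we are done.

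In every other case the box meets $O(\log M)$ classes. So we may assume that $u$ is a wave of class $(N,\beta)$ to which Lemma \ref{high} applies. Note that $\beta\gtrsim M^{-4}$.

Set
$$D_0=1+M\beta+M^2\gamma^2/N.$$
Decompose $W=\sum W_D$ smoothly, with $D=2^lD_0\lesssim M$. Here $W_D$ has $\theta$-frequency of size $\sim D$ for $l\ge1$, and $O(D_0)$ for $l=0$. The modes of $v$ satisfy $\lambda^2=n^2+O(M^2\gamma^2)$. Hence the $t$-frequencies of $W_D$ are $O(Nh)$, where
$$h=(MD+M^2\gamma^2)/N.$$
By almost orthogonality again, it is enough to bound $\int u_1\overline{u_2}W_D$, where $u_1,u_2$ are as in Lemma \ref{high} with this $h$. Put $U(D)=\beta^{-2}+\min\{h,H\}$.

\smallskip
\emph{Step 2: the size of $W_D$.} Let
$$G=(M/\gamma)^{1/2},\qquad Y=M^{4/3}/G=M^{5/6}\gamma^{1/2},$$
so that $\gamma^{-2}\lesssim G\lesssim M^{2/3}\lesssim Y$. Define
$$V(D)=\begin{cases}G,&\beta^{-2}\le M^{2\ep}Y,\\ G\min\{1,\beta^2(\gamma^{-2}+D)\},&\beta^{-2}>M^{2\ep}Y.\end{cases}$$
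We claim that
\begin{equation}\label{W}
\|1_AW_D\|_2^2+M^{-2}\|1_A\partial_xW_D\|_2^2\lesssim M^{C\ep}V(D).
\end{equation}
The derivative only changes the shift of one factor, so we consider $W_D$ itself. The bound by $G$ is Proposition \ref{L4} applied to $v$.

If $\beta^{-2}>M^{2\ep}Y$, the layer $A$ has width $O(M^{-\ep}\gamma^2)$. By \eqref{size}, the radial factors of $v$ are $O(1/\gamma)$ there. Split $v=\sum v_I$ according to intervals $I$ of length $D$ in $n$. Only products $v_I\overline{v_{I'}}$ with $\operatorname{dist}(I,I')\lesssim D$ contribute to $W_D$. At each fixed $r$ in $A$, Lemma \ref{blocks}(b) therefore gives
$$\|W_D\|_2^2\lesssim\Big(\sum_I\|v_I\|_4^2\Big)^2\lesssim M^\ep G(\gamma^{-2}+D).$$
Integrating over $A$ proves \eqref{W}.

Interpolate \eqref{W} with the trivial $L^\infty$ bound $M^C$. This shows that \eqref{W} also holds with the exponent $(p/2)'$ in place of $2$, if $p<4$ is close enough to $4$.

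\smallskip
\emph{Step 3: a gain for large $D$.} We claim that
\begin{equation}\label{gain}
\Big|\int u_1\overline{u_2}W_D\Big|\lesssim M^{C\ep}\Big(\frac{D_0}D+\frac MN\Big)\big(U(D)V(D)\big)^{1/2}.
\end{equation}
If $D\lesssim D_0$, this is H\"older's inequality with Lemma \ref{high} and \eqref{W}. That case covers $\beta>1/2$. So assume $D>D_0$ and $\beta\le1/2$, in which case $n\sim N$ for all modes of $u$.

Let $y_1,y_2$ be the radial factors of a mode of $u_1$ and a mode of $u_2$. By \eqref{ode},
$$(n_1+n_2)(n_1-n_2)\,y_1y_2=(\lambda_1^2-\lambda_2^2)r^2y_1y_2+\partial_x\big(y_2\partial_xy_1-y_1\partial_xy_2\big).$$
This is local conservation of mass. Use it to substitute for $y_1y_2$, and integrate the last term by parts against $W_D\,r^2dx$. There are no boundary terms.

The factor $(n_1+n_2)^{-1}=\int_0^\infty e^{-sn_1}e^{-sn_2}ds$ can be absorbed into the coefficients of $u_1$ and $u_2$, and contributes $O(1/N)$. The factors $(n_1-n_2)^{-1}$ and $\lambda_1^2-\lambda_2^2$ act on $W_D$ as $\partial_\theta^{-1}$ and $\partial_t$. By Bernstein's inequality they contribute $O(1/D)$ and $O(Nh)$. H\"older's inequality now bounds the two terms by $M^{C\ep}(U(D)V(D))^{1/2}$ times
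$$\frac{Nh}{ND}=\frac MN+\frac{M^2\gamma^2}{ND}\qquad\text{and}\qquad\frac{N\beta\cdot M}{ND}=\frac{M\beta}D,$$
respectively. This proves \eqref{gain}.

\smallskip
\emph{Step 4: conclusion.} We always have $U(D)\lesssim N^{2/3}$ and $V(D)\lesssim M^{2/3}$. So the term $M/N$ in \eqref{gain} contributes $O(M^{2/3+C\ep})$. Also $U(D)/D$ and $V(D)/D$ are nonincreasing. It remains to show that
\begin{equation}\label{last}
U(D_0)V(D_0)\lesssim M^{4/3+2\ep}.
\end{equation}
For $D=D_0$ we have $h\lesssim1+M^2\beta/N+M^2\gamma^2/N$. From $\min\{a,H\}\le a^{1/3}H^{2/3}$ we get
$$U(D_0)\lesssim\beta^{-2}+M^{2/3}+\min\big\{M,(M^2\gamma^2/\beta)^{1/3}\big\}.$$
The minimum is at most $\beta^{-2}$ if $\beta\le M^{-1/2}$. Otherwise it is at most $M^{5/6}\gamma^{2/3}\lesssim Y$. Thus $U(D_0)\lesssim\beta^{-2}+Y$.

If $\beta^{-2}\le M^{2\ep}Y$, then \eqref{last} follows from $GY=M^{4/3}$. If not, then
$$U(D_0)V(D_0)\lesssim G(\gamma^{-2}+D_0).$$
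In this case $\beta\le Y^{-1/2}$ and $1/N\lesssim\beta^3\le Y^{-3/2}$. Since $Y^{3/2}\gtrsim M$ and $Y^{5/2}=M^{25/12}\gamma^{5/4}\gtrsim M^2\gamma^2$, we obtain
$$\gamma^{-2}+D_0\lesssim Y+MY^{-1/2}+M^2\gamma^2Y^{-3/2}\lesssim Y.$$
So \eqref{last} holds again. Summing over the $O(\log M)$ values of $D$ finishes the proof.
\end{proof}

Let $u,v$ be solutions of frequencies $N\ge M$. Summing Proposition \ref{bil} over the classes of $v$, we get
$$\|uv\|+M^{-1}\|u\nabla v\|\lesssim M^{1/3+\ep}$$
in $L^2([0,1]\times\D)$. Integration by parts gives
$$\|v\nabla u\|^2\le\|v\Delta u\|\,\|uv\|+2\|v\nabla u\|\,\|u\nabla v\|.$$
Since $(2N)^{-2}\Delta u$ is again a solution of frequency $N$, we conclude that $\|v\nabla u\|\lesssim NM^{1/3+\ep}$. Theorem \ref{main} is proved.

The passage to the nonlinear equation follows \cite{BGT05}, with the treatment of the boundary due to Anton \cite{An2}; see also \cite{Ji}.

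\begin{proof}[Proof of Corollary \ref{wp}]
Let $\|u\|_{X^{s,b}}=\|e^{-it\Delta}u\|_{H^b(\R;H^s)}$, and fix $1/3<\sigma<s$. Let $u_i$ be spectrally localized to $\sqrt{-\Delta}\in[N_i,2N_i)$. Writing the $u_i$ as superpositions of modulated solutions, Theorem \ref{main} extends to functions in $X^{0,b}$ for every $b>1/2$. Sobolev embedding gives the same estimate with $b=1/4$ and a larger power of the smaller frequency. By interpolation, there is $b'<1/2$ such that
\begin{equation}\label{xsb}
\|u_1u_2\|_{L^2}+N_1^{-1}\|u_2\nabla u_1\|_{L^2}\lesssim\min\{N_1,N_2\}^\sigma\|u_1\|_{X^{0,b'}}\|u_2\|_{X^{0,b'}}.
\end{equation}
For $N_1\ge N_2\ge N_3$, and with any of the factors conjugated, we deduce
\begin{equation}\label{quad}
\Big|\int_{\R\times\D}u_0u_1u_2u_3\Big|\lesssim\min\Big\{1,\frac{N_1^2}{N_0^2}\Big\}(N_2N_3)^\sigma\prod_{i=0}^3\|u_i\|_{X^{0,b'}}.
\end{equation}
Indeed, if $N_0\le N_1$, pair $u_0$ with $u_2$ and $u_1$ with $u_3$. Otherwise write $u_0=N_0^{-2}\Delta\tilde u_0$, and move $\Delta$ onto $u_1u_2u_3$ by Green's formula. The resulting terms contain one Laplacian, or gradients on two different factors. In each term we can form two pairs which separate $\tilde u_0$ from $u_1$ and contain at most one gradient each. Then \eqref{xsb} applies.

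Summing \eqref{quad} over dyadic frequencies, with Schur's test in $(N_0,N_1)$, gives
$$\|u_1\overline{u_2}u_3\|_{X^{s,-b'}}\lesssim\prod_{i=1}^3\|u_i\|_{X^{s,b'}}$$
for arbitrary $u_i$. Choose $1/2<b<1-b'$. On $[-T,T]$ the Duhamel operator maps $X^{s,-b'}$ to $X^{s,b}$ with norm $O(T^{1-b-b'})$; see \cite[\S2]{BGT05}. Hence the integral form of \eqref{nls} is a contraction on a ball of $X^{s,b}\subset C([-T,T];H^s)$, with $T$ depending only on the $H^s$ norm of the data. The solution is unique in $X^{s,b}$, and it is a Lipschitz function of the data on bounded sets.
\end{proof}

\end{document}
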